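\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\D}{\nabla}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Riem}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Persistent singularities of the Ricci flow and Ricci-flat cones}
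\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that from dimension five on, the singularities of the Ricci flow cannot in general be removed by surgery, even for generic initial data. On every closed manifold of dimension $n\geq 5$ whose universal cover is not spin, we find an open set of metrics with the following property. Every continuation of the flow that retains the standard heat kernel and $\eps$-regularity estimates fails to be a closed oriented manifold, or even orbifold, at all times of a long interval. The non-orbifold points have positive $(n-5)$-dimensional measure. If in dimension five they are conical, then some of their links have nonzero signature. This suggests that the stable Ricci-flat cone over $\CC P^2$ is a permanent feature of generic five-dimensional Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

This article is about what a Ricci flow can look like after its first singular time. In the known theories of Ricci flow with surgery, the flow is a closed manifold or orbifold at all but a discrete set of times. We prove that no such theory can cover generic initial data in dimension five or higher, unless it gives up the basic estimates of the smooth flow.

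By a \emph{weak Ricci flow} we mean a Ricci flow spacetime, possibly incomplete, that starts from a closed Riemannian manifold and retains three estimates: the gradient and concentration bounds for the heat kernel, the upper bound for its total mass, and the $\eps$-regularity theorem for Perelman's entropy. The precise statement is Definition \ref{defweak}. The constants are arbitrary, and at time $t$ the estimates are only required at the scale $\sqrt t$. Nothing is assumed about how singularities are resolved at smaller scales.

\subsection{Motivation I: Generic Ricci flow and surgery}
In dimension three the flow can be continued by surgery \cite{Pe2}, and also in a canonical way \cite{KL,BK}. In higher dimensions, surgery has been carried out under curvature conditions such as positive isotropic curvature, where orbifold points have to be admitted \cite{CTZ,Br}. Without curvature conditions there are too many singularity models. The hope, going back to Hamilton and to Cao-Hamilton-Ilmanen \cite{CHI}, is that generic flows only meet the stable ones. As recently formulated by Naff-Ozuch \cite{NO2}, an open dense set of initial metrics in dimension four and higher should lead to a manageable list of topological surgeries.

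In dimension four there is good evidence for this picture. The blowdown shrinker of Feldman-Ilmanen-Knopf \cite{FIK} is linearly stable \cite{NO1}. Kim-Ozuch \cite{KO} proved that it forms from an open set of initial metrics, and that the flow then continues smoothly on the blown down manifold. In dimension five and higher, Angenent-Knopf \cite{AK} showed that continuation through a conical singularity need not be unique. Their examples do have smooth continuations, however, and are not claimed to be generic.

\subsection{Motivation II: Stable Ricci-flat cones}
Hall-Haslhofer-Siepmann \cite{HHS} proved that the Ricci-flat cone over $\CC P^2$ is stable, while many other five-dimensional Ricci-flat cones are not. In their study of a conjecture of Ilmanen, they observed that no smooth flow can come out of a cone whose link does not bound. They concluded by asking for a good notion of singular Ricci flow.

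One could try to dismiss cones such as $C(\CC P^2)$ as irrelevant to flows with smooth initial data, precisely because their links do not bound. We will see that the opposite is true. Non-bounding singularities are created from smooth data, and this cannot be prevented by perturbing the data.

\subsection{Heuristics about blowing down in families}
Consider a five-manifold that locally looks like a family, parametrized by $z\in\RR$, of blowups of $\CC^2$ with exceptional spheres of radius $\alpha(z)$. At time $t$ the spheres with $\alpha(z)^2\ll t$ should have been blown down, while those with $\alpha(z)^2\gg t$ should still be there. The signature of the cross-section then jumps by one across the region $\alpha(z)^2\approx t$. Since the signature is a cobordism invariant, this region must contain a singular point. As time passes, the singular point moves along the $z$-axis, but it does not go away.

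We cannot follow the flow through the region $\alpha(z)^2\approx t$, and we do not need to. It is enough to control the flow on a closed hypersurface surrounding this region, and there the entropy is close to zero.

\subsection{The results}
We write $\MM_t$ for the time-$t$ slice of a weak Ricci flow and $\overline{\MM}_t$ for its metric completion. The constants in Definition \ref{defweak} are fixed throughout.

\begin{theorem}\label{thm1}
Let $M$ be a closed manifold of dimension $n\geq 5$ whose universal cover is not spin, and let $\Theta>1$. Then there is a nonempty $C^5$-open set $\UU$ of metrics on $M$ with the following property. For every weak Ricci flow on $[0,\Theta]$ starting in $\UU$, and every $t\in[1,\Theta]$, the space $\overline{\MM}_t$ is not a closed oriented orbifold.
\end{theorem}

Orbifold structures are always understood to extend the smooth structure of $\MM_t$, but we do not require the metric to extend smoothly. In particular, no metric in $\UU$ admits a flow with surgery up to time $\Theta$, through closed oriented manifolds or orbifolds, that retains the three estimates above. We also obtain a lower bound for the size of the singular set:

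\begin{theorem}\label{thm2}
In Theorem \ref{thm1}, suppose that $\overline{\MM}_t$ is compact and that an open subset $X^\circ\supset\MM_t$ is an oriented orbifold. Then $\HH^{n-5}(\overline{\MM}_t\setminus X^\circ)>0$.
\end{theorem}

The same proof applies to spin manifolds such as $\mathbb{H}P^2\times S^k$ with $k\geq1$, where it gives singularities of codimension at most nine, see Theorem \ref{thmgeneral}. Concerning Motivation II, we prove:

\begin{theorem}\label{thm3}
In Theorem \ref{thm1}, let $n=5$. Suppose that $\MM_t$ is oriented and that $\overline{\MM}_t$ is compact and obtained by adding finitely many cone points. Then at least two of their links have nonzero signature. In particular, if the cones are Ricci-flat, then there are at least two cones over positive Einstein four-manifolds with nonzero signature.
\end{theorem}

These theorems are obstructions. We do not construct weak flows beyond the first singular time, and we do not identify the singularities that they must have. For this reason the following is only a conjecture:

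\begin{conj}\label{conj1}
For $n=5$, the metrics constructed below admit weak Ricci flows which, at almost every time, are smooth apart from finitely many points modelled on the Ricci-flat cone over $\CC P^2$.
\end{conj}

Let us mention the closest earlier ideas. Our cobordism argument is a dynamical version of the one in \cite{HHS}, and uses Thom's description of Pontryagin classes by signatures of fibres \cite{Th}. It is familiar that necks such as $\RR P^2\times\RR$ force orbifold points. The signature obstruction is of a different kind, since orbifold points do not remove it. Persistent singularities also occur in the K\"ahler-Ricci flow through singularities \cite{ST}, but there both the data and the continuation are restricted to be K\"ahler. Our mechanism is not K\"ahler, because holomorphic curves have constant area in families.

Section \ref{secweak} introduces weak Ricci flows, and Section \ref{secinitial} the initial metrics. We estimate the entropy in Section \ref{secentropy}, and use this in Section \ref{secregular} to identify a large regular part of the flow. The main step, a signature computation, is in Section \ref{secsignature}. Section \ref{secproofs} completes the proofs.

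\section{Basic facts about weak Ricci flows}\label{secweak}

A \emph{Ricci flow spacetime} \cite{KL} is a manifold $\MM$ with a time function $t:\MM\to[0,T]$ that is a submersion, a vector field $\partial_t$ with $\partial_t t=1$, and metrics $g_t$ on the slices $\MM_t$ whose Lie derivative along $\partial_t$ is $-2\Rc$. One should think of $\MM$ as the regular part of a singular flow. We write $x(s)$ for the point at time $s$ on the integral curve of $\partial_t$ through $x$. If this point exists, we say that $x$ \emph{survives} to time $s$.

Let $(M,g_0)$ be a closed connected Riemannian $n$-manifold with distance function $d_0$. For a probability measure $\nu=v^2dV_0$, Perelman's entropy \cite{Pe1} is
\begin{equation}
\WW(\nu,t)=\int_M\left(4t\abs{\D v}^2+tRv^2-v^2\log v^2\right)dV_0-\tfrac n2\log(4\pi t)-n.
\end{equation}
Fix a constant $H\geq1$ and a function $\eps:(0,1]\to(0,1]$.

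\begin{definition}\label{defweak}
A \emph{weak Ricci flow} starting at $(M,g_0)$ is a Ricci flow spacetime that agrees with the smooth flow of $(M,g_0)$ for a short time, together with probability measures $\nu_x=K(x,\cdot)\,dV_0$ on $M$ for $x\in\MM_t$, $t>0$. We require that $K$ is smooth and positive, and that the following hold.
\begin{enumerate}[(W1)]
\item For $u\in C^\infty(M)$, the function $Pu(x)=\int u\,d\nu_x$ solves the heat equation with initial value $u$, and $\abs{\D Pu}\leq H\sup\abs{\D u}$. Moreover, each $x\in\MM_t$ has a \emph{centre} $c(x)\in M$ with $\int d_0(c(x),\cdot)^2d\nu_x\leq Ht$.
\item If $R_{g_0}\geq-B$ with $B\geq0$, then $\int_{\MM_t}K(x,y)\,dV_t(x)\leq He^{Bt}$ for all $y\in M$.
\item If $x\in\MM_t$, $\eta\in(0,1]$ and $\WW(\nu_x,t)\geq-\eps(\eta)$, then $x$ is \emph{$\eta$-regular}. This means that the ball $B_t(x,\sqrt t)$ has compact closure in $\MM_t$, that its points survive on $[t/4,\min(2t,T)]$, and that $\abs{\Riem}\leq\eta/t$ there.
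\end{enumerate}
We call $x$ \emph{regular} if it is $1$-regular.
\end{definition}

Smooth closed Ricci flows satisfy these conditions, with $K$ the heat kernel and with $H$ and $\eps$ depending only on $n$. Indeed, the gradient bound is the maximum principle, and centres exist by \cite[Section 3]{Bam1}. Condition (W2) follows from $\frac{d}{dt}\int K\,dV_t=-\int RK\,dV_t$. For (W3), Perelman's monotonicity shows that the pointed Nash entropy at scale $\sqrt t$ is at least $\WW(\nu_x,t)$. One then applies the $\eps$-regularity theorem of Hein-Naber \cite{HN} in the form given by Bamler \cite[Section 10]{Bam1}. These remarks only serve to justify the definition.

We fix a centre $c(x)$ for each $x$. By (W1),
\begin{equation}\label{centrevalue}
\abs{Pu(x)-u(c(x))}\leq\sqrt{Ht}\,\sup\abs{\D u}.
\end{equation}

\begin{lemma}\label{lemcentres}
There is a constant $C_1=C_1(n,H)$ such that:
\begin{enumerate}[(i)]
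\item $d_0(c(x),c(x'))\leq Hd_t(x,x')+C_1\sqrt t$ for $x,x'\in\MM_t$.
\item If $x\in\MM_t$ is regular, then $d_0(c(x),c(x(s)))\leq C_1\sqrt t$ for all $s\in[t/2,\min(2t,T)]$.
\item $c(y(s))\to y$ as $s\to0$, for every $y\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a smooth approximation of $d_0(c(x),\cdot)$ with $\abs{\D u}\leq1$. Then (i) follows from (\ref{centrevalue}) and the gradient bound. If $x$ is regular, the interior derivative estimate for the heat equation gives $\abs{\partial_tPu}=\abs{\Delta Pu}\leq Ct^{-1/2}$ along $x(s)$ for the stated range of $s$. Together with (\ref{centrevalue}) this proves (ii). Finally, (\ref{centrevalue}) and the initial condition give $u(c(y(s)))\to u(y)$ for every smooth $u$, which is (iii).
\end{proof}

\section{The initial metrics}\label{secinitial}

Let $d\in\{2,4,8\}$. Write the round metric on $S^{2d-1}$ as $\gamma_v+\gamma_h$, the sum of its vertical and horizontal parts for the Hopf fibration $S^{2d-1}\to S^d$. Let $Y$ be the associated $\RR^d$-bundle over $S^d$, with radial coordinate $r$. This is the complex, quaternionic or octonionic projective plane with one point removed. For $\alpha>0$ the formula
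\begin{equation}
h_\alpha=dr^2+r^2\gamma_v+(r^2+\alpha^2)\gamma_h
\end{equation}
defines a smooth metric on $Y$, isometric to $\alpha^2h_1$. For $\alpha=0$ it gives the flat metric $h_0$ on $\{r>0\}=\RR^{2d}\setminus\{0\}$. With $b^2=r^2+\alpha^2$, O'Neill's formula yields
\begin{equation}\label{scalarfibre}
R(h_\alpha)=-2d\,\frac{b''}{b}-d(d-1)\left(\frac{b'^2}{b^2}+\frac{2b'}{rb}-\frac{4}{b^2}+\frac{r^2}{b^4}\right)=\frac{2d(d-2)\alpha^2}{b^4}\geq0.
\end{equation}
For $d=2$ this is the scalar-flat Burns metric, see \cite{LB}.

Let $k\geq1$ and $n=2d+k$, and let $z$ be the coordinate on $\RR^k$. Outside a compact set, $(Y,h_1)$ is bi-Lipschitz to the exterior of a Euclidean ball, so it satisfies the Hardy and Sobolev inequalities. The former passes to $Y\times\RR^k$ by integrating over $z$, and the latter by its equivalence with the on-diagonal heat kernel bound \cite{Va}. By scaling, compactly supported functions on $(Y\times\RR^k,h_\alpha+\abs{dz}^2)$ thus satisfy
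\begin{equation}\label{hardy}
\int\frac{v^2}{\alpha^2+r^2}+\lVert v\rVert_{2n/(n-2)}^2\leq C\int\abs{\D v}^2,
\end{equation}
with $C$ independent of $\alpha$.

Fix a cutoff function $\varphi(r)$ with values in $[0,1]$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Let $\bar h_\alpha$ be obtained from $h_\alpha$ by replacing $\alpha^2$ with $\alpha^2\varphi(r)$. We denote by $\LL(g)$ the Hirzebruch $L$-form of degree $2d$ of a metric $g$, a polynomial of degree $d$ in the curvature. Gluing $(Y,\bar h_1)$ into a large flat torus and applying the signature theorem, we see that
\begin{equation}\label{Lintegral}
\int_Y\LL(\bar h_1)=\pm1.
\end{equation}

From now on, $M$ is a closed connected $n$-manifold containing $Y\times\RR^k$ as an open subset. Put $\psi(z)=\varphi(\abs z)$. For $0<a<1/e$ we define
\begin{equation}
g_a=\abs{dz}^2+\bar h_{\alpha(z)},\qquad\alpha(z)=a^{\psi(z)},\qquad\text{on }N=\{r<5,\ \abs z<5\}.
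\end{equation}
Outside $\{r\leq2,\ \abs z\leq2\}$ this does not depend on $a$, and we extend it to $M$ by a fixed metric. Set
\begin{equation}
\ell=\abs{\log a},\qquad S=\{r=0,\ \abs z\leq2\},\qquad\UU_a=\{g_0:\lVert g_0-g_a\rVert_{C^5(g_a)}<a^3\}.
\end{equation}
In Sections \ref{secinitial}--\ref{secregular} we assume $g_0\in\UU_a$. Constants $C$ may depend on $M$, $H$ and the fixed choices, but not on $a$, $g_0$, $t$ or the flow.

\begin{lemma}\label{leminitial}
The metric $g_0$ has the following properties.
\begin{enumerate}[(i)]
\item $R\geq-C\ell^2$.
\item $\lVert v\rVert_{2n/(n-2)}^2\leq C\int_M(\abs{\D v}^2+\ell^2v^2)$ for all $v$.
\item For every $\delta>0$ there is $\theta>0$ such that, if $a\leq\theta$, every ball $B(y,\rho)$ with $\rho\leq\theta\min(d_0(y,S),\ell^{-1})$ has a chart in which $g_0$ is within a factor $1+\delta$ of the Euclidean metric.
\end{enumerate}
\end{lemma}

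\begin{proof}
Since $\abs{\Riem(g_a)}\leq Ca^{-2}$, it suffices to treat $g_a$, and only on $N$. The function $b=(r^2+\alpha^2\varphi)^{1/2}$ satisfies $\abs{\D_z^jb}\leq C\ell^jb$ for $j=1,2$. The scalar curvature of $g_a$ is
\begin{equation}
R(\bar h_\alpha)-2d\,\frac{\Delta_zb}{b}-d(d-1)\frac{\abs{\D_zb}^2}{b^2}.
\end{equation}
The first term is nonnegative for $r\leq1$ by (\ref{scalarfibre}), and bounded for $r\geq1$. This gives (i).

Over a cube of side $\ell^{-1}$ in $\RR^k$, the function $\alpha$ changes by a bounded factor. There $g_a$ is uniformly equivalent to a product $h_{\alpha_0}+\abs{dz}^2$. So (ii) follows from (\ref{hardy}) and a partition of unity with gradient at most $C\ell$.

Finally, the fibre $\bar h_\alpha$ has uniformly bounded geometry at the scale $\min(1,b)$, and this scale is at least a fixed multiple of $\min(1,d_0(y,S))$. Over a distance $\theta/\ell$ in $z$, the fibre metric changes by a factor $1+O(\theta)$. This gives (iii).
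\end{proof}

\section{Estimates for the entropy}\label{secentropy}

For a Lipschitz function $v$ on $(M,g_0)$ with $\int v^2=1$, we write
\begin{equation}
D(v)=\int\abs{\D v}^2,\qquad\EE_t(v)=4tD(v)-\int v^2\log v^2-\tfrac n2\log(4\pi t)-n.
\end{equation}
We always assume $t\leq\ell^{-2}$. Let us collect three facts.

First, Jensen's inequality and Lemma \ref{leminitial}(ii) give $\int v^2\log v^2\leq\frac n2\log(C(D(v)+\ell^2))$. Hence
\begin{equation}\label{coercive}
\EE_t(v)\geq2tD(v)-C.
\end{equation}

Second, suppose that $v$ is supported in a chart where $g_0$ is within a factor $1+\delta$ of the Euclidean metric, with $\delta$ small. Then the isoperimetric inequality holds there with almost the Euclidean constant. Schwarz symmetrization and the Euclidean logarithmic Sobolev inequality give
\begin{equation}\label{almosteuclid}
\EE_t(v)\geq-C\delta.
\end{equation}

Third, let $\chi_1^2+\chi_2^2=1$, and put $p_j=\int\chi_j^2v^2$ and $v_j=\chi_jv/\sqrt{p_j}$. Terms with $p_j=0$ are omitted. Then
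\begin{equation}\label{localize}
\EE_t(v)\geq p_1\EE_t(v_1)+p_2\EE_t(v_2)-4t\int v^2\left(\abs{\D\chi_1}^2+\abs{\D\chi_2}^2\right).
\end{equation}
Indeed, the difference of the two sides is $\sum_j\left(\int v^2\chi_j^2\log\chi_j^2-p_j\log p_j\right)$, which is nonnegative by Jensen's inequality.

The next lemma says that a small sphere is invisible to the entropy at large scales.

\begin{lemma}\label{leminvisible}
For every $\delta>0$ there is $\lambda_0$ such that, if $\lambda=\sqrt t/a\geq\lambda_0$ and $v$ is supported in $\{r<1,\ \abs z<1\}$, then $\EE_t(v)\geq-\delta$.
\end{lemma}

\begin{proof}
We may assume $\EE_t(v)\leq0$, so that $tD(v)\leq C$ by (\ref{coercive}). Choose $\chi_1,\chi_2$ as functions of $\log r$, with $\chi_1=0$ for $r\geq\lambda^{2/3}a$, with $\chi_2=0$ for $r\leq\lambda^{1/3}a$, and with $\abs{\D\chi_j}\leq C/(r\log\lambda)$. In the region under consideration $g_a=h_a+\abs{dz}^2$. By Hardy's inequality (\ref{hardy}), the error term in (\ref{localize}) is at most $CtD(v)/\log^2\lambda\leq C/\log^2\lambda$.

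On the support of $v_2$, the metric $g_0$ is within a factor $1+C\lambda^{-2/3}$ of $h_0+\abs{dz}^2$. Thus $\EE_t(v_2)\geq-C\lambda^{-2/3}$ by (\ref{almosteuclid}). On the support of $v_1$ we have $a^2+r^2\leq2\lambda^{4/3}a^2$, so Hardy's inequality gives $tD(v_1)\geq\lambda^{2/3}/C$. By (\ref{coercive}), $\EE_t(v_1)\geq0$ for large $\lambda$. The claim now follows from (\ref{localize}).
\end{proof}

\begin{prop}\label{propregular}
For every $\eta\in(0,1]$ there is $\Lambda_\eta$ with the following property. Let $\MM$ be a weak Ricci flow starting at $g_0\in\UU_a$, and assume $a\leq\Lambda_\eta^{-1}$ and $\ell\sqrt t\leq\Lambda_\eta^{-1}$. Then $x\in\MM_t$ is $\eta$-regular in each of the following cases:
\begin{enumerate}[(a)]
\item $d_0(c(x),S)\geq\Lambda_\eta\sqrt t$.
\item $c(x)\in\{r\leq\frac12,\ \abs z\leq\frac12\}$ and $\sqrt t\geq\Lambda_\eta a$.
\end{enumerate}
\end{prop}

\begin{proof}
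Write $\nu_x=v^2dV_0$. For $\rho\geq1$, choose $\chi_1$ supported in $B(c(x),2\rho\sqrt t)$ and equal to $1$ on $B(c(x),\rho\sqrt t)$, with $\abs{\D\chi_j}\leq C/(\rho\sqrt t)$. By (W1) we have $p_2\leq H/\rho^2$. Lemma \ref{leminitial}(i), together with (\ref{coercive}) and (\ref{localize}), gives
\begin{equation}
\WW(\nu_x,t)\geq p_1\EE_t(v_1)-C\rho^{-2}-C\ell^2t.
\end{equation}
Fix $\rho$ so that $C\rho^{-2}\leq\eps(\eta)/3$, and then take $\Lambda_\eta$ large. The last term is at least $-\eps(\eta)/3$. So is the first, by Lemma \ref{leminitial}(iii) and (\ref{almosteuclid}) in case (a), and by Lemma \ref{leminvisible} in case (b). Now apply (W3).
\end{proof}

\section{The regular part of the flow}\label{secregular}

Away from $S$, we now show that the flow consists exactly of the points that come from the initial manifold. Thus nothing disappears there, and no additional sheets appear. Put
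\begin{equation}
C_0=4C_1,\qquad\Lambda=\Lambda_1+C_0+1,
\end{equation}
where $\Lambda_1$ is the constant of Proposition \ref{propregular} for $\eta=1$.

\begin{lemma}\label{lemsurvive}
Assume $a\leq\Lambda_1^{-1}$, $\ell\sqrt t\leq\Lambda_1^{-1}$ and $t\leq T$.
\begin{enumerate}[(i)]
\item If $y\in M$ and $d_0(y,S)>\Lambda\sqrt t$, then $y$ survives to time $t$. For $0<s\leq t$, the point $y(s)$ is regular and $d_0(c(y(s)),y)\leq C_0\sqrt s$.
\item If $x\in\MM_t$ and $d_0(c(x),S)\geq2\Lambda\sqrt t$, then $x=y(t)$ for a point $y$ as in (i).
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix $s\leq t$ and put $s_j=2^{-j}s$. By Lemma \ref{lemcentres}(iii), for all large $J$ the point $y(s_J)$ exists and its centre is within $\sqrt t$ of $y$. Suppose that $y(s_J),\ldots,y(s_{j+1})$ are regular. Then $y(s_j)$ exists, and Lemma \ref{lemcentres}(ii) gives
\begin{equation}\label{drift}
d_0(c(y(s_j)),c(y(s_J)))\leq C_1\sum_{i>j}\sqrt{s_i}\leq C_0\sqrt{s_j}.
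\end{equation}
So the centre of $y(s_j)$ has distance at least $\Lambda_1\sqrt t$ from $S$, and $y(s_j)$ is regular by Proposition \ref{propregular}(a). The same applies to $y(s_J)$ itself. By induction $y(s)$ exists and is regular. Letting $J\to\infty$ in (\ref{drift}) with $j=0$ gives the distance bound.

For (ii), run the induction backwards in time. The points $x(2^{-j}t)$ exist and are regular, and their centres stay within $C_1\sum_{i\geq0}2^{-i/2}\sqrt t\leq C_0\sqrt t$ of $c(x)$. For small times $\MM$ is the smooth flow of $M$, so $x=y(t)$ for some $y\in M$. By Lemma \ref{lemcentres}(iii) we have $d_0(y,c(x))\leq C_0\sqrt t$, and hence $d_0(y,S)>\Lambda\sqrt t$.
\end{proof}

In particular, the flow of $\partial_t$ defines an open embedding
\begin{equation}
\iota:U\to\MM_t,\qquad\iota(y)=y(t),\qquad U=\{y\in M:d_0(y,S)>\Lambda\sqrt t\}.
\end{equation}

\section{The signature of the fibres}\label{secsignature}

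Write $z=(z_1,z')\in\RR\times\RR^{k-1}$. Let $Z\subset N$ be the boundary of
\[
\{r\leq3,\ 0\leq z_1\leq3,\ z'=0\},
\]
with the corners rounded inside $\{r>5/2\}$. It consists of two faces, over $z=0$ and $z=(3,0)$, joined by a part on which $g_a$ is flat. The face over $0$ contains a sphere of radius comparable to $a$, and the other face contains a sphere of unit size.

Fix a smooth map $u:M\to\RR^k$, independent of $a$, with the following properties. It depends only on $(r,z)$ in $N$, and it is constant outside a compact subset of $N$. It has $0$ as a regular value, with $u^{-1}(0)=Z$. Finally,
\begin{equation}
u=z\ \text{ near }\{r\leq\tfrac52,\ z=0\},\qquad u=(3-z_1,z')\ \text{ near }\{r\leq\tfrac52,\ z=(3,0)\}.
\end{equation}
Such a map is obtained from a defining function of $Z$ in $Y\times\RR$, together with $z'$, by cutting off away from $Z$. Since $r$ and $z$ have bounded gradient, $\abs{\D u}\leq C$. We put
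\begin{equation}
F=(F_1,F')=Pu:\MM_t\to\RR\times\RR^{k-1}.
\end{equation}
By (W1), $F$ extends to a $C$-Lipschitz map on $\overline{\MM}_t$.

\begin{prop}\label{propsignature}
There is $\kappa>0$ with the following property. Let $\MM$ be a weak Ricci flow starting in $\UU_a$, where $a\leq\kappa$, and let
\begin{equation}\label{timerange}
\kappa^{-1}a^2\leq t\leq\min(T,\kappa\ell^{-2}).
\end{equation}
Assume that $\MM_t$ is oriented and that $\overline{\MM}_t$ is compact. Then the set $E=\{\abs F\leq\sqrt t\}\subset\overline{\MM}_t$ is contained in $\MM_t$, and the regular fibres of $F$ over $\{\abs q<\sqrt t\}$ are closed $2d$-manifolds of signature $\pm1$.
\end{prop}

\begin{proof}
It suffices to prove the conclusion for all late terms of an arbitrary sequence of such flows and times along which
\begin{equation}\label{limits}
a\to0,\qquad a^2/t\to0,\qquad\ell^2t\to0.
\end{equation}
We suppress the index of the sequence. Constants may now depend on $\Lambda$. The proof has five steps.

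\emph{Step 1: Locating $E$.} By (\ref{centrevalue}) and Lemma \ref{lemsurvive},
\begin{equation}\label{Fclose}
\abs{F(x)-u(c(x))}\leq C\sqrt t\ \text{ on }\MM_t,\qquad\abs{F\circ\iota-u}\leq C\sqrt t\ \text{ on }U.
\end{equation}
Hence there is $C_2$ such that the set $Q=\{\abs u\leq C_2\sqrt t\}\subset M$ contains $c(x)$ whenever $\abs{F(x)}\leq2\sqrt t$, and contains $y\in U$ whenever $\abs{F(\iota(y))}\leq2\sqrt t$. Since $t\to0$, each point of $Q$ is of one of the following types:
\begin{enumerate}
\item[(0)] $r\leq2$ and $\abs z\leq C_2\sqrt t$,
\item[(1)] $r\leq2$ and $\abs{z-(3,0)}\leq C_2\sqrt t$,
\item[(2)] $2<r<4$.
\end{enumerate}
Points of types (1) and (2) have distance at least $1/4$ from $S$. Thus Proposition \ref{propregular} applies to every $x\in\MM_t$ with $\abs{F(x)}\leq2\sqrt t$, and $B_t(x,\sqrt t)$ has compact closure in $\MM_t$. It follows that $E\subset\MM_t$, and $E$ is compact.

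The regular fibres of $F$ over $\{\abs q<\sqrt t\}$ are therefore closed oriented manifolds with trivial normal bundle, and they are mutually cobordant. Let $\sigma$ be their common signature. By Fubini's theorem and the signature theorem,
\begin{equation}\label{sigmaformula}
\sigma=\int_{\MM_t}F^*\omega\wedge\LL(\hat g)
\end{equation}
for every metric $\hat g$ on $\MM_t$ and every $k$-form $\omega$ of integral one supported in $\{\abs q<\sqrt t\}$. We choose $\omega$ with $\abs\omega\leq Ct^{-k/2}$.

\emph{Step 2: An annulus around the small sphere.} Fix a constant $A$, large compared to $\Lambda$, $H$ and $C_2$. Consider the regions
\begin{align*}
\Omega&=\{A\sqrt t\leq r\leq2A\sqrt t,\ \abs z\leq C_2\sqrt t\},\\
\Omega'&=\{\tfrac12A\sqrt t\leq r\leq3A\sqrt t,\ \abs z\leq A\sqrt t\}.
\end{align*}
Both lie in $U$. We claim that, after rescaling by $t^{-1}$,
\begin{equation}\label{annulus}
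\iota^*g_t-(h_0+\abs{dz}^2)\to0\quad\text{in }C^2(\Omega).
\end{equation}
By (\ref{limits}), the rescaled initial metric converges to the flat one in $C^5$ on $\Omega'$ and on its $\sqrt t$-neighbourhood.

Let $y\in\Omega'$ and $0<s\leq t$. By Lemma \ref{lemcentres}(i) and Lemma \ref{lemsurvive}, the ball $B_s(y(s),\sqrt t)$ consists of points $y'(s)$ with $d_0(y',y)\leq C\sqrt t$, where $C$ does not depend on $A$. So these balls are compactly contained in the flow on $U\times[0,t]$, and $\abs{\Riem}\leq1/s$ on them. We use the local curvature estimate of Chen \cite[Theorem 3.1]{Ch}: if the balls $B_s(y,\rho)$ are compactly contained in a Ricci flow, with $\abs{\Riem}\leq\rho^{-2}$ on the initial ball and $\abs{\Riem}\leq1/s$ on the later ones, then $\abs{\Riem}\leq C_n\rho^{-2}$ on $B_s(y,\rho/2)$. With $\rho=\sqrt t$ this gives
\[
\abs{\Riem}\leq C/t\quad\text{on }\Omega'\times[0,t].
\]
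Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} then bound the first three derivatives of the rescaled curvature near $\Omega$, up to time zero. So the rescaled metrics $\iota^*g_t$ are bounded in $C^3$ near $\Omega$.

On the other hand, fix $\theta\in(0,1]$. Proposition \ref{propregular}(b) applies to $y(\theta t)$ for every $\eta$, far enough along the sequence. Hence $t\sup_{\Omega'}\abs{\Riem}\to0$ at time $\theta t$. Integrating the flow equation and using dominated convergence, we obtain (\ref{annulus}) in $C^0$. The $C^3$-bound upgrades this to $C^2$.

\emph{Step 3: The choice of $\hat g$.} On a neighbourhood of $Z\setminus S$, let $g^*$ be the flat metric $h_0+\abs{dz}^2$, except near the face over $(3,0)$, where we let $g^*=\bar h_1+\abs{dz}^2$. The two prescriptions agree for $r\geq2$. Choose $\zeta\in C_c^\infty(U)$, with values in $[0,1]$ and supported in the domain of $g^*$, as follows. At points of $Q$ of types (1) and (2), let $\zeta=1$. At points of type (0), let $\zeta=1-\varphi(r/(A\sqrt t))$. Define
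\begin{equation}
\hat g=\iota_*\big(\zeta g^*+(1-\zeta)\iota^*g_t\big)\ \text{ on }\iota(U),\qquad\hat g=g_t\ \text{ elsewhere}.
\end{equation}
This is a smooth metric on $\MM_t$. We divide $E$ into three parts. Let $E_1$ consist of the points $\iota(y)\in E$ with $y$ of type (1). Let $E_2$ consist of those with $y$ of type (2), or of type (0) with $r>2A\sqrt t$. Let $E_0$ be the rest. The metric $\hat g$ is flat on $E_2$, so this part does not contribute to (\ref{sigmaformula}).

\emph{Step 4: The large sphere.} On $E_1$ we have $\hat g=\iota_*(\bar h_1+\abs{dz}^2)$. The contribution of $E_1$ is thus
\[
\pm\int_W(F\circ\iota)^*\omega\wedge\LL(\bar h_1),\qquad W=\{r<\tfrac52,\ \abs{z-(3,0)}<\rho_0\},
\]
where $\rho_0>0$ is a small fixed radius. The closed form $\LL(\bar h_1)$ is supported in $\{r\leq2\}$. By (\ref{Fclose}), along the linear homotopy from $F\circ\iota$ to $u$, the pullback of $\omega$ stays supported in $\{\abs{z-(3,0)}\leq C\sqrt t\}$. By Stokes' theorem we may therefore replace $F\circ\iota$ by $u=(3-z_1,z')$. By (\ref{Lintegral}), the contribution of $E_1$ is exactly $\pm1$.

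\emph{Step 5: The small sphere.} By Step 1 and Lemma \ref{lemsurvive}, every point of $E_0$ has its centre in
\[
G=\{r\leq3A\sqrt t,\ \abs z\leq C_2\sqrt t\}.
\]
By Proposition \ref{propregular}(b) and (\ref{limits}), we have $t\sup_{E_0}\abs{\Riem(g_t)}\to0$. On $E_0$ the metric $\hat g$ differs from $g_t$ only in $\iota(\Omega)$. So (\ref{annulus}) shows that the two metrics are uniformly equivalent on $E_0$, and that
\begin{equation}\label{smallcurv}
t\sup_{E_0}\abs{\Riem(\hat g)}\to0.
\end{equation}

It remains to bound the volume. Let $G'$ be the $\sqrt{2Ht}$-neighbourhood of $G$. Since $a^2\leq t$, we have $\vol_0(G')\leq Ct^{n/2}$. By (W1), $\nu_x(G')\geq\frac12$ for all $x\in E_0$. Hence (W2) and Lemma \ref{leminitial}(i) give
\begin{equation}
\vol_t(E_0)\leq2\int_{G'}\int_{\MM_t}K(x,y)\,dV_t(x)\,dV_0(y)\leq Ct^{n/2}.
\end{equation}
Using $\abs{dF}\leq C$, (\ref{smallcurv}) and $n=2d+k$, we conclude that
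\begin{equation}
\left|\int_{E_0}F^*\omega\wedge\LL(\hat g)\right|\leq Ct^{-k/2}\cdot o(t^{-d})\cdot t^{n/2}=o(1).
\end{equation}
Altogether $\sigma=\pm1+o(1)$. Since $\sigma$ is an integer, the proposition follows.
\end{proof}

\section{Persistent singularities and cones over four-manifolds}\label{secproofs}

We can now prove the general form of our result.

\begin{theorem}\label{thmgeneral}
Let $d\in\{2,4,8\}$ and $k\geq1$, and let $M$ be a closed manifold containing $Y\times\RR^k$ as an open subset. Let $a$, $\MM$ and $t$ be as in Proposition \ref{propsignature}. Suppose that an open subset $X^\circ\supset\MM_t$ of $\overline{\MM}_t$ is an oriented orbifold. Then
\begin{equation}
\HH^{k-1}(\overline{\MM}_t\setminus X^\circ)\geq C^{-1}t^{(k-1)/2}.
\end{equation}
In particular, $X^\circ\neq\overline{\MM}_t$.
\end{theorem}

\begin{proof}
Let $\Sigma=\overline{\MM}_t\setminus X^\circ$, a compact set. We claim that $F'(\Sigma)$ contains every $q'\in\RR^{k-1}$ with $\abs{q'}<\sqrt t/2$. For $k=1$ this means that $\Sigma$ is nonempty. Since $F'$ is $C$-Lipschitz, the claim implies the theorem.

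Suppose that $q'\notin F'(\Sigma)$. Choose a $(k-1)$-form $\xi$ on $\RR^{k-1}$ of integral one, supported in $\{\abs{\,\cdot\,}<\sqrt t/2\}$ and away from $F'(\Sigma)$. For $k=1$ take $\xi=1$. Choose a function $\beta(q_1)$ equal to $0$ for $q_1\leq0$ and to $1$ for $q_1\geq\sqrt t/2$. Then $\omega=d\beta\wedge\xi$ has integral one and is supported in $\{\abs q<\sqrt t\}$.

The map $F$ is continuous on $X^\circ$ and smooth near the compact set $E\subset\MM_t$. Approximate it uniformly by a smooth map $\tilde F$ on the orbifold $X^\circ$ that agrees with $F$ near $E$. If the approximation is close enough, then $\tilde F^*(\beta\xi)$ has compact support in $X^\circ$, and $\tilde F^*\omega=F^*\omega$. Let $\hat g$ be any smooth orbifold metric on $X^\circ$. By (\ref{sigmaformula}) and Stokes' theorem,
\begin{equation}
\sigma=\int_{X^\circ}\tilde F^*\omega\wedge\LL(\hat g)=\int_{X^\circ}d\big(\tilde F^*(\beta\xi)\wedge\LL(\hat g)\big)=0.
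\end{equation}
This contradicts Proposition \ref{propsignature}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2}]
We may assume that $M$ is connected. Since its universal cover is not spin, the Hurewicz theorem gives a map $S^2\to M$ on which $w_2(M)$ is nonzero. Since $n\geq5$, we can take it to be an embedding. Its normal bundle is the unique nontrivial bundle of rank $n-2$ over $S^2$. A tubular neighbourhood is therefore diffeomorphic to $Y\times\RR^{n-4}$, with $d=2$.

Choose $a\leq\kappa$ so small that $\Theta\kappa^{-1}a^2\leq\kappa\ell^{-2}$. This is possible because $a\abs{\log a}\to0$. Definition \ref{defweak} is invariant under parabolic rescaling. Hence Theorem \ref{thmgeneral} shows that $\UU=\kappa a^{-2}\,\UU_a$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We undo the rescaling, so that Proposition \ref{propsignature} applies with $k=1$. By assumption, each added point $p_j$ has a punctured neighbourhood diffeomorphic to $(0,1)\times\Sigma_j$, for a closed oriented four-manifold $\Sigma_j$. We have $\abs{F(p_j)}>\sqrt t$. Let $q$ be a regular value of $F$ with $\abs q<\sqrt t$, and remove small conical neighbourhoods of the points $p_j$. The sets $\{F\geq q\}$ and $\{F\leq q\}$ become oriented cobordisms from $F^{-1}(q)$ to unions of links. Therefore
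\begin{equation}
\sum_{F(p_j)>0}\sign(\Sigma_j)=-\sum_{F(p_j)<0}\sign(\Sigma_j)=\pm1,
\end{equation}
and each of the two sums has a nonzero term. The link of a five-dimensional Ricci-flat cone is Einstein with $\Rc=3\gamma$, which gives the last statement.
\end{proof}

We close with the evidence for Conjecture \ref{conj1}. In Bamler's structure theory for limits of smooth flows \cite{Bam2}, the static tangent flows are Ricci-flat cones, so these are the natural models for singularities that last for an interval of time. The simplest link allowed by Theorem \ref{thm3} is $\CC P^2$. Its cone is stable, whereas the cones over the K\"ahler-Einstein blowups of $\CC P^2$ are unstable \cite{HHS}. Moreover, the Ricci flow of a warped product $ds^2+\phi(s)^2\gamma$ with $\Rc(\gamma)=3\gamma$ reduces to the same equations whether $\gamma$ is the round metric or the Fubini-Study metric. Every rotationally symmetric flow in dimension five thus has a twin in which the smooth poles are replaced by tips modelled on $C(\CC P^2)$. A proof of the conjecture would require a construction of such flows without symmetry, which remains open.

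\end{document}
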